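\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, mathrsfs, amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.54cm]{geometry}

\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Xr}{X^{\mathrm{reg}}}
\newcommand{\pmin}{\varphi_{\min}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{ttheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
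\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Codimension 1 foliations on varieties of general type]{Classification of codimension 1 foliations with non-big canonical class on varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FF$ be a codimension 1 foliation on a projective manifold of general type. We prove that if $K_{\FF}$ is not big, then $\FF$ is birational to a tautological foliation on $(\DD^N\times Y)/\Gamma$, where $\Gamma$ is an irreducible lattice and $Y$ is of general type. Nothing is assumed about the dimension, the singularities or the algebraic rank. We also prove that $\nu(K_{\FF})\geqslant \rk\FF$ for foliations of any rank on manifolds of general type.
\end{abstract}

\maketitle

\section{Introduction}

A foliation $\FF$ on a complex projective manifold $X$ comes with two canonical classes, $K_X$ and $K_{\FF}$. One would like to know how much of the positivity of the first is inherited by the second. Pseudoeffectivity is always inherited, by a theorem of Campana and P\u{a}un \cite{CP19}. Bigness is not, and on surfaces the exceptions were found by Brunella \cite{Bru03} and McQuillan \cite{McQ08}.

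\begin{theorem}\label{surf}
A foliation with reduced singularities and non-big canonical class on a surface of general type is birational to an isotrivial fibration or to a Hilbert modular foliation.
\end{theorem}

Golota \cite{Gol21} posed the problem of extending this theorem to codimension 1 foliations on threefolds of general type, and proved two results for non-big $K_{\FF}$. The first concerns foliations with canonical singularities and positive algebraic rank on threefolds. Their algebraic part is birationally isotrivial. If it has rank 1, then the transcendental part has numerical dimension 1, and it is Hilbert modular provided that $\FF$ is non-abundant. The second result holds in any dimension: a purely transcendental $\FF$ with $\operatorname{codim}\Sing\FF\geqslant 3$ is the pullback of a Hilbert modular foliation by a morphism generically finite onto its image. The hypothesis on $\Sing \FF$ is needed there to apply the Baum--Bott formula. To our knowledge the general case has remained open, even in dimension 3.

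We solve the problem in all dimensions. The answer is given by the following examples.

\begin{construction}
Let $\DD$ be the unit disc. Let $N\geqslant 1$ and let $\Gamma\subset\Aut(\DD)^N$ be an irreducible lattice, cocompact if $N=1$. Let $Y$ be a projective manifold of general type, possibly a point, and let $\Gamma$ act on $Y$ through a homomorphism to the finite group $\Aut(Y)$. The equation $dz_1=0$ defines a codimension 1 foliation $\FF_{\Gamma,Y}$ on the quasi-projective variety $(\DD^N\times Y)/\Gamma$. Its algebraic rank is $\dim Y$. For $N=1$ it is an isotrivial fibration.
\end{construction}

\begin{ttheorem}[A]
Let $\FF$ be a codimension 1 foliation, with arbitrary singularities, on a projective manifold $X$ of general type and dimension $n\geqslant 2$. If $K_{\FF}$ is not big, then $(X,\FF)$ is birationally equivalent to $\big((\DD^N\times Y)/\Gamma,\ \FF_{\Gamma,Y}\big)$ for some $N$, $\Gamma$ and $Y$ as above. If $\FF$ has canonical singularities, the converse also holds.
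\end{ttheorem}

On threefolds there are thus exactly three types, $N=1,2,3$. The abundant case of algebraic rank 1, which is allowed in \cite[Theorem A]{Gol21}, does not occur. In the purely transcendental case $X$ itself is birational to a quotient of the polydisc. The first step of the proof works in any codimension.

\begin{ttheorem}[B]
Every foliation $\FF$ on a projective manifold of general type satisfies $\nu(K_{\FF})\geqslant\rk\FF$.
\end{ttheorem}

Products show that this bound is sharp. The next corollary answers the first two questions at the end of \cite{Gol21}, and the third one when $X$ is of general type.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem (A), let $K_{\FF}$ be not big. Then $\nu(K_{\FF})=n-1$. If $\FF$ is algebraically integrable, then $\kappa(K_{\FF})=n-1$. Otherwise $N^*_{\FF}+D$ is pseudoeffective for a reduced invariant divisor $D$, and $\kappa(K_{\FF})=-\infty$ if $\FF$ has canonical singularities.
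\end{corollary}

Our starting point is Brunella's idea \cite{Bru03}: a metric on $K_{\FF}$ defined leaf by leaf has positive curvature, and the kernel of the curvature gives a transverse foliation. We use Bergman kernels in place of the Poincar\'e metric. The main difficulty is to control the leaves on which the metric degenerates. On surfaces this is done by McQuillan's theory of entire curves. We use instead a sequence of algebraic curves whose genus grows no faster than their degree. Their limit shows that the bad leaves form a closed pluripolar set, and a volume estimate then shows that this set is a union of algebraic leaves. As in \cite{Gol21}, the map to a polydisc quotient comes from a theorem of Touzet \cite{Tou16}.

Section \ref{prelim} fixes notation and states the main results that we quote. Theorem (B) is proved in Section \ref{pos}, and Section \ref{berg} studies Bergman kernels of leaves. Sections \ref{prod} and \ref{trans} construct a local product structure and a transverse metric. Section \ref{class} completes the classification.

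\section{Preliminaries}\label{prelim}

\subsection{Foliations and weights}
We use the standard terminology for foliations and numerical dimension, as in \cite[Section 2]{Gol21}. Throughout, $X$ is a projective manifold of general type of dimension $n$, and $r=\rk\FF\geqslant1$. Leaves are taken in $\Xr=X\setminus\Sing\FF$. A flow box is written $P\times Q$, with coordinates $(z,w)$ and plaques $P_w=P\times\{w\}$. The letters $c,C$ denote positive constants.

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\omega_{\DD}=-2dd^c\log(1-|\zeta|^2)$. A \emph{weight} $\phi$ on a line bundle is a singular metric $e^{-\phi}$. If $\phi$ is a weight on $K_X$, $K_{\FF}$ or $\det N^*_{\FF}$, then $e^{\phi}$ is a volume form on $X$, on leaves or on transversals. Such weights are pulled back as volume forms, that is, with the Jacobian.

We refer to \cite{Dem, GZ17} for pluripotential theory. Plurisubharmonic (psh) weights extend across analytic sets of codimension $\geqslant2$, and across closed pluripolar sets near which they are locally bounded above. A pseudoeffective line bundle has a psh weight with \emph{minimal singularities}, which dominates every other psh weight up to a constant. If $\phi$ is a psh weight on a line bundle that is not big, then by \cite[Proposition 1.22]{BEGZ10} the non-pluripolar product vanishes:
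\begin{equation}\label{zeromass}
\langle (dd^c\phi)^n\rangle=0.
\end{equation}

By Kodaira's lemma $lK_X\sim A+E$ with $A$ very ample and $E$ effective. We may require $E$ to contain any given proper subvariety. A basis $(a_i)$ of $H^0(X,A)$ and an equation $s_E$ of $E$ give a weight
\begin{equation}\label{kod}
\phi_X=\tfrac1l\log\textstyle\sum|s_Ea_i|^2,\qquad dd^c\phi_X=\omega+\tfrac1l[E],
\end{equation}
where $\omega$ is a K\"ahler form. We normalize it by $\int_Xe^{\phi_X}=1$.

We need a weak form of the Ahlfors--Schwarz lemma.

\begin{lemma}\label{schwarz}
Let $v$ be psh on a polydisc with centre $0$ and radii $R_1,\dots,R_n$. Suppose that, outside a proper analytic subset, $v$ is continuous and $(dd^cv)^n\geqslant ce^v$. Then $e^{v(0)}\leqslant C(n,c)\prod R_i^{-2}$.
\end{lemma}

\begin{proof}
On a slightly smaller polydisc let $v_0$ be the Poincar\'e solution of $(dd^cv_0)^n=ce^{v_0}$. Let $h\not\equiv0$ be a holomorphic function vanishing on the analytic subset, with $|h|\leqslant1$. The open set $\{v+\varepsilon\log|h|>v_0\}$ is relatively compact in $\{h\ne0\}$. The comparison principle gives $\int e^v\leqslant\int e^{v_0}$ over this set, so it is empty. Let $\varepsilon\to0$.
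\end{proof}

\subsection{Three quoted theorems}
The first is a recent refinement of Fujita approximation, due to Trusiani \cite[Theorem B and Lemma 4.3]{Tru26}. The assertion about $E_j$ is the orthogonality estimate \cite[Theorem 4.1]{BDPP13}.

\begin{theorem}\label{fujita}
Let $L$ be a big $\mathbb{Q}$-divisor on $X$. There are birational morphisms $p_j\colon X_j\to X$ from projective manifolds and decompositions $p_j^*L=\alpha_j+E_j$, with $\alpha_j$ ample and $E_j$ effective, such that $\alpha_j^n\to\vol(L)$ and $(K_{X_j/X}+E_j)\cdot\alpha_j^{n-1}\to0$.
\end{theorem}

The second is the Ohsawa--Takegoshi theorem with optimal constant \cite{GuZ15}.

\begin{theorem}\label{OT}
Let $w\colon \Omega\to Q$ be a submersion from a Stein manifold to a disc centred at $0$, with fibres $\Omega_w$. Let $\phi$ be a psh weight on a line bundle $L$. Every holomorphic section $s$ of $K_{\Omega_0}+L$ with $\int_{\Omega_0}|s|^2e^{-\phi}\leqslant1$ extends to a section $\tilde s$ of $K_{\Omega/Q}+L$ such that the mean over $Q$ of $\int_{\Omega_w}|\tilde s|^2e^{-\phi}$ is at most $1$.
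\end{theorem}

The third is \cite[Theorem 2]{Tou16}.

\begin{theorem}\label{touzet}
Let $\FF$ be a codimension 1 foliation on a projective manifold, and let $D$ be a reduced invariant normal crossing divisor. Suppose that $N^*_{\FF}+D$ is pseudoeffective and $\kappa(N^*_{\FF}+D)=-\infty$. Then $\FF$ is the pullback of a tautological foliation by a morphism to the Baily--Borel compactification of $\DD^N/\Gamma$, where $N\geqslant2$ and $\Gamma\subset\Aut(\DD)^N$ is an irreducible lattice.
\end{theorem}

Such a lattice is arithmetic. Its projection to the product of any nonempty proper set of factors is injective and has dense image.

\section{Positivity along the leaves}\label{pos}

In this section the rank of $\FF$ is arbitrary. The curvature computation below is the one used by Enoki \cite{Eno88} to prove semistability of tangent sheaves.

\begin{proposition}\label{leafpos}
There is a psh weight $\varphi_0$ on $K_{\FF}$ with the following property. The restriction $h$ to $\FF$ of the absolutely continuous part of $dd^c\varphi_0$ is positive definite almost everywhere, and $\tr h^{-1}$ is locally integrable on $\Xr\setminus E$.
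\end{proposition}

\begin{proof}
By \cite{CP19}, $K_{\FF}+sA$ is big for rational $s>0$. Theorem \ref{fujita} gives $p\colon X'\to X$ and $p^*(K_{\FF}+sA)=\alpha+E'$ with $(K_{X'/X}+E')\cdot\alpha^{n-1}\leqslant\alpha^n$. Put $\FF'=p^{-1}\FF$. Holomorphic forms defining $\FF$ pull back to holomorphic forms, so $K_{\FF'}\leqslant p^*K_{\FF}+K_{X'/X}$. Hence $K_{\FF'}\cdot\alpha^{n-1}\leqslant2\alpha^n$.

The volume form $p^*e^{\phi_X}$ is $|t|^{2/l}$ times a smooth positive one, where $t$ defines $p^*E+lK_{X'/X}$. By Yau's theorem on degenerate Monge--Amp\`ere equations \cite{Yau78}, the class $\alpha$ contains a positive current $\omega_s$ with bounded coefficients, smooth and K\"ahler on $\{t\neq0\}$, such that $\omega_s^n=(\alpha^n)\,p^*e^{\phi_X}$. Let $Z$ be a divisor containing $\{t=0\}$ and $\Sing\FF'$. Put $h_s=\omega_s|_{\FF'}$. The weight $\psi=\log\det h_s$ on $K_{\FF'}$ is smooth off $Z$ and locally bounded above on $X'$.

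Off $Z$ the Ricci form of $\omega_s$ is $-p^*\omega$. Curvature decreases in subbundles, so the symmetry of the K\"ahler curvature tensor gives
$$n\,dd^c\psi\wedge\omega_s^{n-1}\geqslant \tr_{h_s}(p^*\omega|_{\FF'})\ \omega_s^n\geqslant0.$$
Let $\psi_1$ be a smooth weight on $K_{\FF'}$, and put $u=\psi-\psi_1+\delta\log\|s_Z\|^2$ with $\delta>0$. Then $u\to-\infty$ along $Z$. Take smooth convex functions $\chi_j$, constant near $-\infty$, with $\chi_j'\uparrow1$. Stokes' formula for $\chi_j(u)$ gives $\int\chi'_j(u)\,dd^cu\wedge\omega_s^{n-1}\leqslant0$. Letting $j\to\infty$ and then $\delta\to0$, we get $\int_{X'\setminus Z}dd^c\psi\wedge\omega_s^{n-1}\leqslant K_{\FF'}\cdot\alpha^{n-1}$. Therefore
$$\int_X\tr_{h_s}(\omega|_{\FF})\,e^{\phi_X}\leqslant2n.$$

Let $dd^c\varphi_0$ be a weak limit of the currents $p_*(\omega_s+[E'])$ as $s\to0$. Work in a flow box relatively compact in $\Xr\setminus E$. The function $h\mapsto\tr h^{-1}$ is convex and decreasing, so its integral stays bounded if we replace $h_s$ by the restriction to $\FF$ of a convolution of these currents. Let $s\to0$, then let the radius of convolution tend to $0$, and apply Fatou's lemma.
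\end{proof}

\begin{proof}[Proof of Theorem (B)]
Regularization of currents, as in \cite[Section 2]{Bou02}, and Fatou's lemma bound the movable intersection product from below:
$$\langle K_{\FF}^r\rangle\cdot\{\omega\}^{n-r}\geqslant\int_X(dd^c\varphi_0)_{ac}^r\wedge\omega^{n-r}>0.$$
This implies $\nu(K_{\FF})\geqslant r$ by \cite[Section 6]{Leh13}.
\end{proof}

\section{Bergman kernels of the leaves}\label{berg}

From now on $\FF$ has codimension 1, so $r=n-1$. Fix a psh weight $\pmin$ on $K_{\FF}$ with minimal singularities.

\subsection{Plurisubharmonic variation}
We use holonomy tubes, which go back to Ilyashenko and Suzuki for foliations by curves (see \cite{Bru10}). Let $\tau\colon Q\to\Xr$ be a transversal disc in a flow box, and let $w$ be the first integral with $w\circ\tau=\mathrm{id}$. Continue $w$ along all leafwise paths starting on $\tau(Q)$. The germs obtained form a connected open subset $\UU$ of the \'etal\'e space of $\mathscr O_{\Xr}$, called the \emph{tube}. It is a Hausdorff manifold with a local biholomorphism $e\colon\UU\to\Xr$ and a submersion $w\colon\UU\to Q$. The fibre over $w$ is the holonomy cover $\wt L_{\tau(w)}$ of the leaf through $\tau(w)$. The flow box embeds in $\UU$, and $dw$ trivializes $e^*N^*_{\FF}$.

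\begin{lemma}\label{stein}
Let $\tau(Q)$ lie in an affine open set $X'\subset\Xr$ on which $N^*_{\FF}$ is trivial. Then $e^{-1}(X')$ is an open subset of a Stein manifold $\Omega$, \'etale over $X'$, to which $w$ extends as a submersion $\Omega\to Q$ with $\Omega_0=\wt L_{\tau(0)}\cap e^{-1}(X')$.
\end{lemma}

\begin{proof}
The envelope of holomorphy of the Riemann domain $e^{-1}(X')$ is Stein and \'etale over $X'$ \cite{Ros63}. The function $w$ extends to it with the same range. Since the points of $\UU$ are germs of $w$, the domain embeds in its envelope. If $\theta$ generates $N^*_{\FF}$, the unit $dw/\theta$ extends as a unit. The connected component of $\{w=0\}$ through $\tau(0)$ is \'etale over a leaf of $\FF|_{X'}$, and it contains the covering space $\wt L_{\tau(0)}\cap e^{-1}(X')$ of this leaf as an open set. By uniqueness of path lifting the two coincide. Finally, remove the other components of $\{w=0\}$; the complement of a hypersurface in a Stein manifold is Stein.
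\end{proof}

For $x\in\Xr$ and $m\geqslant1$ let $\HH_m(x)$ be the Hilbert space of holomorphic sections of $mK_{\FF}$ on $\wt L_x$ with
$$\|s\|^2=\int_{\wt L_x}|s|^2e^{-(m-1)\pmin}<\infty.$$
On a tube we write $\|\cdot\|_w$ for the norm on the fibre over $w$. Taking suprema over vectors of norm at most $1$, put
$$B_m(x)=\sup|s(x)|^2,\qquad W_m(x)=\sup\big|\det(s_i,\partial_{z_1}s_i,\dots,\partial_{z_r}s_i)_{0\leqslant i\leqslant r}(x)\big|^2.$$
Both are real analytic on each leaf, and $W_m=B_m^{r+1}\det(\partial_z\bar\partial_z\log B_m)$ where $B_m>0$. The next statement is a version of Berndtsson's theorem \cite{Ber06}, proved by the method of \cite{GuZ15}.

\begin{proposition}\label{psh}
Each of $\log B_m$ and $\log W_m$ is identically $-\infty$ or extends to a psh weight on a positive multiple of $K_{\FF}$ over $X$. If $\xi(w)\in\HH_m(\tau(w))^*$ is a finite combination, with holomorphic coefficients, of evaluations along holomorphic sections of a tube, then $\|\xi\|^2$ is subharmonic.
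\end{proposition}

\begin{proof}
Let $x_i\to x$ in a tube. Unit vectors $s_i\in\HH_m(x_i)$ are locally uniformly bounded, by the mean value inequality on plaques. A subsequence converges in each product chart to a section on $\wt L_x$. Its norm is at most $1$ by Fatou's lemma, since $e^{-\pmin}$ is lower semicontinuous. So all the functions in question are upper semicontinuous.

Let $\tau$ be a small transversal centred at $x$, and let $s\in\HH_m(x)$ be a unit vector. Extend it to $\tilde s$ by Lemma \ref{stein} and Theorem \ref{OT}. Being locally square integrable, $\tilde s$ extends from $e^{-1}(X')$ to $\UU$. We have
$$\log B_m(\tau(w))\geqslant\log|\tilde s(\tau(w))|^2-\log\|\tilde s\|_w^2.$$
By Jensen's inequality the mean of the right side over $Q$ is at least $\log|s(x)|^2$. Thus $\log B_m$ is subharmonic on transversals. Transverse directions are dense, so it is psh on $\Xr$, and it extends to $X$. The same argument applies to $\log\|\xi\|^2$, and to $\log W_m$ if we extend $r+1$ sections.
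\end{proof}

In particular $B_k\leqslant Ce^{k\pmin}$. Hence a product of $j$ elements of $\HH_k(x)$ lies in $\HH_{jk}(x)$.

The following estimate lets us multiply leafwise sections by pluricanonical forms of $X$. Its proof adapts P\u{a}un's version \cite{Pau07} of Siu's proof of the invariance of plurigenera.

\begin{proposition}\label{paun}
Let $\sigma\in H^0(X,lK_X)$ and $k\geqslant1$. There is a constant $C$ such that every holomorphic section $s$ of $kK_{\FF}$ on any fibre $\wt L$ of any tube satisfies
$$|\sigma|^{2/l}\,\frac{|s|^2}{|dw|^2}\leqslant C\,I\,e^{(k+1)\pmin},\qquad\text{where } I=\int_{\wt L}|s|^2e^{-k\pmin}\frac{\omega^n}{|dw|^2}<\infty.$$
\end{proposition}

\begin{proof}
Choose an ample $A'$ such that, for $0\leqslant b<l$, the bundle $bK_X+A'$ is generated by sections $a_{b,0},\dots,a_{b,n}$. Put $\psi_0=\log\sum|a_{0,i}|^2$. A \emph{chain} on $\wt L_x$ is a sequence of weights $\psi_j=\log\sum_{i=0}^n|g_{j,i}|^2\not\equiv-\infty$, $1\leqslant j\leqslant q$, where the $g_{j,i}$ are holomorphic sections of $j(k+1)K_{\FF}+A'$ and
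$$I_j=\int_{\wt L_x}e^{\psi_j-\psi_{j-1}-k\pmin}<\infty.$$
Let $\Phi_q(x)$ be the supremum of $\psi_q(x)-\sum\log I_j$ over all chains of length $q$. We may rescale a chain so that all $I_j=1$. Then, by Jensen's inequality, the mean of $\psi_j-\psi_{j-1}$ on a ball in a plaque is at most $C$. So $\Phi_q\leqslant Cq$ locally on $\Xr$.

We claim that $\Phi_q$ is psh or identically $-\infty$. Take normalized chains at points $x_i\to x$ with $\psi_q(x_i)$ bounded below. The means of all the $\psi_j$ are then bounded below too, so a subsequence converges to a chain with $I_j\leqslant1$. This proves upper semicontinuity. Given a normalized chain on the central fibre of a tube, extend the $g_{j,i}$ to $\Omega$ successively by Theorem \ref{OT}, using the weight $\tilde\psi_{j-1}+k\pmin$ at the $j$-th step. By induction the extensions are locally square integrable on $\UU$, hence holomorphic there. Each $I_j(w)$ has mean at most $1$, and the sub-mean inequality follows as in Proposition \ref{psh}.

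The weights $\Phi_q/q$ extend to $X$, and they remain uniformly bounded above by the maximum principle. Their regularized upper limit is psh on $(k+1)K_{\FF}$ or identically $-\infty$. Therefore $\limsup\Phi_q/q\leqslant(k+1)\pmin+C$.

We may assume that $\sigma$ and $s$ are nonzero on $\wt L$. For $j=al+b$ with $0\leqslant b<l$ take $g_{j,i}=\sigma^aa_{b,i}(s/dw)^j$. This is a chain with $I_j\leqslant CI$, so $\psi_q\leqslant\Phi_q+q\log(CI)$. Divide by $q$ and let $q\to\infty$.
\end{proof}

\subsection{Non-vanishing}
Fix a nonempty affine open set $X^\circ\subset\Xr\setminus E$ with three properties:
\begin{itemize}
\item $N^*_{\FF}$ is trivial on $X^\circ$;
\item there is an \'etale morphism $(z,t)\colon X^\circ\to\CC^r\times\CC$ with $z$ \'etale on the leaves;
\item $X^\circ$ is a closed subvariety of a power of $\CC\setminus\{0,1\}$.
\end{itemize}

\begin{proposition}\label{nonvan}
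We have $W_k\not\equiv0$ for large $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: Rescaling.} By Proposition \ref{leafpos} and Fubini's theorem, there is a plaque in $X^\circ$ on which $\varphi_0$ is psh and the absolutely continuous part $h$ of its Hessian satisfies $\tr h^{-1}\in L^1_{\mathrm{loc}}$. Choose on it a Lebesgue point $x$ of $\tr h^{-1}$ and of the measure $dd^c\varphi_0$. We may assume $z(x)=0$ and $h(x)=\mathrm{Id}$. The part $L$ of $\wt L_x$ over $X^\circ$ is Stein by Lemma \ref{stein}, and $\zeta=\sqrt{k-1}\,z$ makes it a Riemann domain over $\CC^r$.

Put $\phi=(k-1)\varphi_0$ and fix $R>2$. As $k\to\infty$, the Hessian of $\phi$ in the variable $\zeta$ tends to $\mathrm{Id}$ in total variation on every ball, and $\tr h^{-1}\to r$ in $L^1$. So on $\{|\zeta|<4R\}$ we can write $\phi=u_k+2\operatorname{Re}p_k$, with $p_k$ holomorphic and $u_k\to|\zeta|^2$ in $L^1_{\mathrm{loc}}$. By Hartogs' lemma $u_k\leqslant|\zeta|^2+1$ on any given compact set for large $k$. By \cite[Theorem 0.2]{DK01} we have $e^{-u_k}\to e^{-|\zeta|^2}$ in $L^1_{\mathrm{loc}}$.

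\emph{Step 2: An estimate for $\bar\partial$.} Let $\mathcal A=\{2R\leqslant|\zeta|\leqslant3R\}$. We claim that for large $k$ and every smooth closed $(0,1)$-form $g$ supported in $\mathcal A$, the equation $\bar\partial u=g$ has a solution on $L$ with $\|u\|_\phi^2\leqslant C\|g\|_\phi^2$, where $C$ depends only on $r$.

We may work on a smooth strictly pseudoconvex domain in $L$, replace $\phi$ by a convolution, and take weak limits at the end. The bounds used below survive convolution, by convexity. For smooth $\beta=\sum\beta_id\bar\zeta_i$ in the domain of $\bar\partial^*$, the Morrey--Kohn--H\"ormander inequality \cite{Hor65} reads
$$\mathcal Q(\beta):=\int\Big(\sum|\bar\partial\beta_i|^2+h(\beta,\beta)\Big)e^{-\phi}\leqslant\|\bar\partial\beta\|^2_\phi+\|\bar\partial^*\beta\|_\phi^2 .$$
By the usual duality it suffices to prove $\int_{\mathcal A}|\beta|^2e^{-\phi}\leqslant C\mathcal Q(\beta)$.

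Let $\mathcal B$ be a ball of radius $2$ centred in $\mathcal A$, and let $\mathcal Q_{\mathcal B}$ be the part of the integral $\mathcal Q(\beta)$ over $\mathcal B$. Multiplying $\beta$ by a holomorphic unit, we may subtract a pluriharmonic function from $\phi$ on $\mathcal B$. By Step 1 we may thus assume that $\sup_{\mathcal B}\phi$, $\int_{\mathcal B}e^{-\phi}$ and $\int_{\mathcal B}\tr h^{-1}$ are at most $C$. The Cauchy--Schwarz inequality gives $\|\beta\|^2_{L^1(\mathcal B)}\leqslant C\mathcal Q_{\mathcal B}$. H\"ormander's estimate on $\mathcal B$ gives $\beta_i=\beta_i'+\beta_i''$ with $\beta'_i$ holomorphic and $\int_{\mathcal B}|\beta_i''|^2e^{-\phi}\leqslant C\mathcal Q_{\mathcal B}$. Hence $\|\beta_i'\|_{L^1(\mathcal B)}^2\leqslant C\mathcal Q_{\mathcal B}$, and so $|\beta_i'|^2\leqslant C\mathcal Q_{\mathcal B}$ on the concentric unit ball. The integral of $|\beta|^2e^{-\phi}$ over that ball is therefore at most $C\mathcal Q_{\mathcal B}$. Summing over a cover with bounded overlaps proves the claim.

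\emph{Step 3: Sections.} Let $\chi$ be a cut-off function with bounded gradient, equal to $1$ for $|\zeta|\leqslant2R$ and to $0$ for $|\zeta|\geqslant3R$. For $f\in\{1,\zeta_1,\dots,\zeta_r\}$ apply Step 2 to $g=fe^{p_k}\bar\partial\chi$. For large $k$ we have $\|g\|^2_\phi\leqslant CR^{2r+2}e^{-4R^2}$. The section $s=\chi fe^{p_k}-u$ is holomorphic and square integrable, so it extends to $\wt L_x$. It lies in $\HH_k(x)$ because $\varphi_0\leqslant\pmin+C$. If $R$ is large, $se^{-p_k}$ is close to $f$ near $0$. So these $r+1$ sections have nonzero Wronskian at $x$.
\end{proof}

Fix such a $k$, write $B=B_k$ and $W=W_k$, and put
$$\varphi=\tfrac1k\log\big(B+e^{k\pmin}\big).$$
This psh weight also has minimal singularities. Its restriction to a plaque is bounded near each point where $W>0$, and satisfies $dd^c\varphi\geqslant c\,dd^c\log B>0$ near such a point.

\section{The local product structure}\label{prod}

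From now on we assume that $K_{\FF}$ is not big.

\subsection{Limits of algebraic curves}
We use Demailly's approximation of $\varphi$ by Bergman kernels on $X$ \cite{Dem12}. For a fixed, sufficiently ample $A'$ it gives sections $\sigma_{j,i}$ of $jK_{\FF}+A'$ such that $\varphi_j=\frac1j\log\sum_i|\sigma_{j,i}|^2$ satisfies, in local trivializations,
$$\varphi(x)-C/j\leqslant\varphi_j(x)\leqslant\sup\nolimits_{|y-x|<\delta}\varphi(y)+C_\delta/j.$$
Hence $\varphi_j\to\varphi$ in capacity, and $(dd^c\varphi_j)^r\to(dd^c\varphi)^r$, on every open subset of $X$ or of a plaque where $\varphi$ is locally bounded. We multiply the $\sigma_{j,i}$ by a basis of $H^0(X,A)$ and enlarge $A'$ accordingly. Let $p_j\colon X_j\to X$ resolve the base locus of the resulting linear system, and let $H_j$ be its moving part. Then $H_j-p_j^*A$ is nef. The intersection $C_j$ of $r$ general members is a smooth connected curve, whose image meets $X^\circ$ and is not tangent to $\FF$.

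\begin{lemma}\label{curves}
We have $g(C_j)+A\cdot C_j=O(j^r)$ and $K_{\FF}\cdot C_j=o(j^r)$.
\end{lemma}

\begin{proof}
For a fixed divisor $D$ choose a smooth very ample $D'$ with $D'-D$ ample. Since $K_{\FF}$ is not big, $jK_{\FF}+D-D'$ has no sections. Restricting to $D'$ gives $h^0(jK_{\FF}+D)=O(j^r)$. By Kawamata--Viehweg vanishing, $H^0(K_{X_j}+nH_j)\to H^0(K_{C_j}+H_j)$ is onto. Therefore
$$g(C_j)-1+H_j^n\leqslant h^0\big(X,K_X+n(jK_{\FF}+A')\big)=O(j^r).$$
As $A\cdot C_j\leqslant H_j^n$, this proves the first assertion. For the second, put $\alpha=H_j/j$. Siu's inequality, in the form \cite[Corollary 3.4]{BFJ09}, gives for $0<t<1$
$$0\leqslant nt\,p_j^*K_{\FF}\cdot\alpha^{r}\leqslant\vol(\alpha+tp_j^*K_{\FF})+Ct^2\leqslant\vol\big((1+t)K_{\FF}+A'/j\big)+Ct^2,$$
with $C$ independent of $j$. Let $j\to\infty$ and then $t\to0$.
\end{proof}

Bounds of this kind are what makes limits of curves laminar in Dujardin's work \cite{Duj03}. We pass to the limit by uniformization. Let $\mathcal D$ be the space of holomorphic maps $\DD\to X^\circ$. Since $X^\circ$ is complete hyperbolic, $f\mapsto f(0)$ is a proper map $\mathcal D\to X^\circ$.

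Remove from $C_j$ the points over $X\setminus X^\circ$ and the zeros of $T_{C_j}\to N_{\FF}$. By Lemma \ref{curves} there are $O(j^r)$ such points, so the remaining curve has hyperbolic area $O(j^r)$. Its universal covering maps form a quotient of $\Aut(\DD)$ by a lattice. Give this quotient the invariant measure whose mass is the $\omega_{\DD}$-area of the curve. Push the measure to $\mathcal D$, average over the choice of $C_j$ with the unitarily invariant probability measure, and divide by $j^r$. We obtain $\Aut(\DD)$-invariant measures $\mu_j$ of bounded mass. A subsequence converges vaguely to a finite invariant measure $\mu$. Let $\MM$ be its support. By Hurwitz's theorem, every $f\in\MM$ either lies in a leaf or is everywhere transverse to $\FF$.

Fix $\chi\in C_c^\infty(\DD)$ with $\chi\geqslant0$, $\chi(0)>0$ and $\int\chi\,\omega_{\DD}=1$. The current $S_j=\int f_*\chi\,d\mu_j$ is the average of $j^{-r}p_{j*}[C_j]$. By Crofton's formula it equals $(dd^c\varphi_j)^r$ off the base locus. On $X^\circ$ the $S_j$ converge to the closed positive current $S=\int f_*\chi\,d\mu$. Thus
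\begin{equation}\label{S1}
S=(dd^c\varphi)^r\quad\text{on open sets where $\varphi$ is locally bounded.}
\end{equation}
For a locally bounded psh function $u$ on an open subset of $X^\circ$ we have
\begin{equation}\label{S2}
dd^cu\wedge S=\int f_*\big(\chi\,dd^c(u\circ f)\big)\,d\mu(f).
\end{equation}
This is clear for smooth $u$, and follows in general by decreasing regularization.

\begin{lemma}\label{harm}
Let $f\in\MM$ be transverse to $\FF$, and let $\psi$ be $\log W$ or $\log B_m$. Then $\psi\circ f$ is harmonic or identically $-\infty$.
\end{lemma}

\begin{proof}
The $\mu_j$-integral of $\int\chi\,dd^c(\psi\circ f')$ over $f'\in\mathcal D$ is at most $Cj^{-r}K_{\FF}\cdot C_j$, which tends to $0$. Each neighbourhood of $f$ has $\mu_j$-measure bounded below for large $j$. So there are $f_i\to f$ with $\psi\circ f_i\not\equiv-\infty$ and $\int\chi\,dd^c(\psi\circ f_i)\to0$. Near $f(0)$ write these discs as graphs $z=g_i(w)$ and $z=g(w)$. Since $e^\psi$ is continuous on plaques, $\psi(g_i(w),w)\to\psi(g(w),w)$ for every $w$. If the limit is not identically $-\infty$, these subharmonic functions converge in $L^1_{\mathrm{loc}}$, and the limit is harmonic. The invariance of $\MM$ gives the same near every point of $\DD$.
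\end{proof}

Call $f\in\MM$ \emph{good} if it is transverse to $\FF$ and $W(f(0))>0$. Then $W\circ f>0$ everywhere. Let $U\subset\Xr$ be the union of the leaves that meet good discs. It is open. Put $\Sigma=\Xr\setminus U$. To study $\Sigma$ we intersect $S$ with a current having continuous potential, as in \cite{Duj04}.

\begin{proposition}\label{polar}
The set $\Sigma$ meets each transversal in a polar set. In particular, $U$ is connected and dense.
\end{proposition}

\begin{proof}
The leaves that miss $X^\circ$ lie in finitely many invariant hypersurfaces, so it suffices to treat a flow box $P\times Q\subset X^\circ$. Suppose that the trace of $\Sigma$ on $Q$ is not polar. Then it supports a nonzero positive measure $dd^cu$ with continuous potential $u(w)$, which does not charge polar sets.

In \eqref{S2}, discs lying in leaves contribute nothing. Neither do good discs, since they avoid $\Sigma$. By Lemma \ref{harm} all other discs lie in $\{W=0\}$. Hence $dd^cu\wedge S$ does not charge $\{W>0\}$.

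On the other hand $dd^cu\wedge S_j\to dd^cu\wedge S$, because $u$ is continuous. The convergence of $(dd^c\varphi_j)^r$ on plaques and Fatou's lemma give
$$dd^cu\wedge S\geqslant\int_Q \mathbf 1_{\{W>0\}}\,(dd^c\varphi|_{P_w})^r\ dd^cu(w).$$
The inner measure is nonzero unless $W$ vanishes identically on $P_w$. This happens only for a polar set of $w$, since $\log W$ is psh. We have reached a contradiction.
\end{proof}

\subsection{Flatness of the Bergman spaces}

\begin{proposition}\label{flat}
Let $m$ be a multiple of $k$. On a sufficiently small tube at any point of $U$ there are holomorphic sections $e_i$ of $mK_{\FF}$ which restrict to an orthonormal basis of $\HH_m$ on every fibre. They are unique up to a constant unitary transformation.
\end{proposition}

\begin{proof}
Moving along the leaf, we may assume that the transversal is a piece of a good disc $f$, centred at $f(0)$. Let $g$ be any holomorphic section of the tube along which $\log B_m$ is harmonic; $f$ is one, by Lemma \ref{harm}. Multiply evaluation along $g$ by a holomorphic unit to get functionals $\xi_g(w)$ of norm $1$. Write $\xi_g(w)=\langle\,\cdot\,,s_g(w)\rangle_w$.

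Let $\xi$ be evaluation along any local holomorphic section of the tube, and put $\gamma=\xi(s_g)$. For holomorphic $a(w)$ and $\varepsilon>0$ the function
$$\varepsilon^{-1}\big(\|\xi_g+\varepsilon a\xi\|^2-1\big)=2\operatorname{Re}(a\gamma)+\varepsilon|a|^2\|\xi\|^2$$
is subharmonic by Proposition \ref{psh}. Letting $\varepsilon\downarrow0$ and changing the sign of $a$, we see that $\operatorname{Re}(a\gamma)$ is harmonic. So $\gamma$ and $w\gamma$ are harmonic, and $\gamma$ is holomorphic. By Hartogs' theorem $s_g$ is holomorphic on the tube. For two such sections $g,g'$, the product $\langle s_g,s_{g'}\rangle_w=\xi_{g'}(s_g)$ and its conjugate are both holomorphic, so it is constant.

Since $B_m\geqslant|s_f|^2$, we can shrink the flow box so that $B_m\geqslant c$ on it. Then $\varphi$ is bounded there. The discs in a small neighbourhood of $f$ in $\MM$ give graphs $g$ over $Q$, and $\log B_m$ is harmonic along them. This neighbourhood has positive measure, while by \eqref{S1} the current $S$ does not charge hypersurfaces in the box. Therefore
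\begin{equation}\label{uniq}
\text{a holomorphic function on the box which vanishes on all these graphs is zero.}
\end{equation}
Apply the Gram--Schmidt process to a countable dense set of the $s_g$. This gives holomorphic sections $e_i$, orthonormal on every fibre, and each $\langle\,\cdot\,,e_i\rangle_w$ is a finite combination of the $\xi_g$.

Any element of $\HH_m$ on any fibre extends, by Theorem \ref{OT}, to a section $\tilde s$ on the tube with $\|\tilde s\|^2_w$ locally integrable. The coefficients $c_i(w)=\langle\tilde s,e_i\rangle_w$ are holomorphic, and $\sum c_ie_i$ converges locally uniformly. The difference $\tilde s-\sum c_ie_i$ vanishes on all the graphs, so it is zero by \eqref{uniq}. Thus the $e_i$ form a basis on every fibre. Finally, if $\|\tilde s\|_w\equiv1$, then $\sum|c_i|^2\equiv1$ and the $c_i$ are constant. This proves uniqueness.
\end{proof}

So the spaces $\HH_m(x)$ form a unitary local system on $U$. On the universal cover $\wt U$ we identify them with a fixed Hilbert space $\mathbf H_m$. Each nonzero $v\in\mathbf H_m$ gives a holomorphic section $v(x)$ of $mK_{\FF}$ on $\wt U$, which does not vanish identically on any plaque. The complement of $U^+=U\cap\{W>0\}$ in $U$ is analytic and contains no plaque.

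The ratios $v/v'$, for $v,v'\in\mathbf H_m$, are constant on the graphs used above. By \eqref{uniq}, any $n$ such ratios, for the same or different $m$, have dependent differentials. Near any point of $U^+$ some $r$ of them are coordinates on the leaves. Hence these ratios are first integrals of a holomorphic foliation by curves $\GG$ on $U^+$, transverse to $\FF$. It is the kernel of $dd^c\log B$. We call coordinates $(z,w)$ \emph{adapted} if $\FF$ and $\GG$ are given by $dw=0$ and $dz=0$.

\subsection{Continuation of the product structure}
For nearby points $x,y$ of $U^+$, let $\Xi(x,y)$ be the point with adapted coordinates $(z(x),w(y))$.

\begin{proposition}\label{bracket}
The map $\Xi$ continues to a meromorphic map $\wt U\times\wt U\dashrightarrow X$, invariant under the diagonal action of $\pi_1(U)$. Moreover:
\begin{enumerate}
\item for fixed $y$, the map $\Xi(\cdot,y)$ is given by ratios of vectors of some $\mathbf H_m$, so it is single-valued on holonomy covers of leaves;
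\item if $P\subset\wt U$ is a plaque and $f\colon\DD\to\wt U$ is transverse to $\FF$, then $\Theta(p,\zeta)=\Xi(p,f(\zeta))$ is a meromorphic map of rank $n$, and it takes no value in $\Sigma$ at its points of holomorphy.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a small adapted box $P\times Q$ and its tube $\UU$. For $z\in P$, evaluation at $(z,w)$ is represented up to a scalar by a unit vector $s_z\in\mathbf H_k$ independent of $w$. So the reproducing kernel satisfies $|K(x,y)|^2=B(x)|s_z(y)|^2$ for $x=(z,w)$ and $y$ in the same fibre. If $B(y)>0$, then
$$\int_{x\in\wt L_y}|K(x,y)|^2B(y)^{-1}e^{-(k-1)\pmin(x)}=1.$$
The preimages of a point $y\in X$ in $\UU$ correspond to the lifts to $\wt L_y$ of plaques of $P\times Q$, and these lifts are disjoint. Integrating against $\omega^n(y)$, and using that $Be^{-(k-1)\pmin}\geqslant c$ on the box, we get
$$\int_{z\in P}\int_{\UU}|s_z|^2B^{-1}\omega^n\leqslant C\int_X\omega^n.$$
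Since $B\leqslant Ce^{k\pmin}$, for some $s=s_z$ the integrals $I(w)$ of Proposition \ref{paun} form an integrable function on $Q$.

Choose a multiple $l$ of $k$ and sections $\sigma_i$ of $lK_X$ whose ratios embed $X$ in a projective space. Put $t_i=\sigma_is^{l+1}/dw^l$ and $m=l(k+1)+k$. These are holomorphic sections of $mK_{\FF}$ on $\UU$, and Proposition \ref{paun} gives $\|t_i\|_w^{2/l}\leqslant CI(w)$. The coefficients $c_a(w)$ of $t_i$ in the basis of Proposition \ref{flat} are combinations of evaluations, hence holomorphic. The subharmonic functions $(\sum_{a\leqslant b}|c_a|^2)^{1/l}$ are bounded in $L^1(Q)$, hence locally uniformly. So $t_i$ is a holomorphic map $Q\to\mathbf H_m$.

Every plaque in $U$ meets $U^+$, so such maps $t_i$ exist near every point of $\wt U$. For $y$ near this point and arbitrary $x\in\wt U$, put
$$\Xi(x,y)=\big[\,t_0(w(y))(x):t_1(w(y))(x):\cdots\big].$$
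The ratios are constant along $\GG$ in the variable $x$. So near a diagonal point over $U^+$ we may replace $x$ by $(z(x),w(y))$, and we recover the original $\Xi$. By the identity theorem these maps glue, take values in $X$, and are invariant under $\pi_1(U)$.

Fix $y$. After dividing the $t_i$ by a power of $w-w(y)$, the vectors $t_i(w(y))$ are not all zero. This gives (1). The set of $x$ where they do not all vanish and $\Xi(x,y)\in\Xr$ is the complement of a proper analytic subset, hence connected. On it $\Xi(\cdot,y)$ is tangent to $\FF$, so its image lies in the leaf through $y$, which is contained in $U$.

Now let $\Theta$ be holomorphic at $(p,\zeta)$, with value in $\Xr$. It sends a neighbourhood of this point in $P\times\{\zeta\}$ into one plaque. The vectors above do not all vanish identically on $P$, so this plaque lies in $U$. Finally, over $U^+\times U$ the map $\Xi$ depends locally only on $(z(x),w(y))$. So $\Theta$ has the same rank as $\Xi$, namely $n$.
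\end{proof}

\section{The transverse metric}\label{trans}

Choose the data \eqref{kod} anew so that $E\supset X\setminus X^\circ$, and put $V=U\setminus E$. The set $X\setminus V$ is closed and pluripolar. The set $V$ is locally pseudoconvex in the affine variety $X\setminus E$, hence Stein.

\begin{proposition}\label{metric}
Let $g$ be a holomorphic function on $V$ with $\int_V|g|^p\omega^n<\infty$ for some $p>0$. Then the graph of $g$ in $X\times\mathbb P^1$ has finite volume. Moreover, there is a psh weight $\lambda$ on $N^*_{\FF}|_U$, locally bounded on $V$, such that:
\begin{enumerate}
\item in each flow box $\lambda$ depends only on $w$, in the frame $dw$;
\item $f^*e^\lambda\leqslant C\omega_{\DD}$ for every holomorphic $f\colon\DD\to U$ transverse to $\FF$;
\item the current $T=dd^c\lambda$ is nonzero on $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: A negatively curved volume form on $V$.} Put $\rho=\log(1+|g|^2)$ and choose $\varepsilon>0$ with $e^{\varepsilon\rho}\in L^2(X)$. By Ko\l odziej's theorem \cite{Kol98} there is a continuous $\frac12\omega$-psh function $u$ on $X$ with $(\frac12\omega+dd^cu)^n=ce^{\varepsilon\rho}\omega^n$. For $0<\delta\leqslant1$ the weight $\Psi_\delta=\phi_X+\delta(u+\varepsilon\rho)$ is continuous on $V$ and satisfies there
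$$dd^c\Psi_\delta\geqslant\tfrac12\omega+\delta\varepsilon\,dd^c\rho,\qquad(dd^c\Psi_\delta)^n\geqslant c_\delta e^{\Psi_\delta}.$$
Take $\delta=1/(l+1)$ and $\Psi=\Psi_\delta=(1-\delta)\phi_X+\delta\Psi_1$.

Let $\Theta$ be as in Proposition \ref{bracket}. Off its indeterminacy locus and $\Theta^{-1}(E)$, it takes values in $V$. Consider a general point of a divisor $\{t=0\}\subset\Theta^{-1}(E)$. Lemma \ref{schwarz}, applied to polydiscs of radius $|t|$ in the $t$-direction, gives $e^{\Theta^*\Psi_1}\leqslant C|t|^{-2}$. Also $e^{\Theta^*\phi_X}\leqslant C|t|^{2/l}$. By the choice of $\delta$, the weight $\Theta^*\Psi$ is bounded above near this point. So it extends as a psh weight to $P\times\DD$, and Lemma \ref{schwarz} applies to it.

\emph{Step 2: Separation of variables.} For $x\in\wt U$ over $U^+$ and $y\in\wt U$, let $\Lambda(x,y)$ be the pullback of $\Psi$ by $\Xi$, with the Jacobian taken in $(z(x),w(y))$. By Step 1 this is a psh weight on $K_{\FF}\boxtimes N^*_{\FF}$, and $\Lambda(x,x)=\Psi(x)$. The set $U$ is a union of leaves, and plaques have locally uniform size on $\Xr$. So Lemma \ref{schwarz} gives a continuous weight $\psi_0$ on $K_{\FF}$, defined on all of $\Xr$, such that
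$$\Lambda(x,f(0))+\log|(w\circ f)'(0)|^2\leqslant\psi_0(x)$$
for every transverse disc $f\colon\DD\to\wt U$. With a star denoting upper regularization, define
$$\lambda(y)=\Big(\sup_x\big(\Lambda(x,y)-\psi_0(x)\big)\Big)^*,\qquad\varphi'(x)=\Big(\sup_{\lambda(y)>-\infty}\big(\Lambda(x,y)-\lambda(y)\big)\Big)^*.$$
These are psh weights, which descend to $U$ and $U^+$ respectively. The weight $\lambda$ satisfies (1) and (2). Since $\varphi'\leqslant\psi_0$, the weight $\varphi'$ extends across the closed pluripolar set $\Xr\setminus U^+$, and then to $X$. Hence $\varphi'\leqslant\varphi+C$. Restricting to the diagonal, we obtain
\begin{equation}\label{dom}
\Psi\leqslant\varphi+\lambda+C\quad\text{on }V.
\end{equation}
In particular $\varphi$ and $\lambda$ are locally bounded on $V$.

\emph{Step 3: The mass of $T\wedge(dd^c\varphi)^r$ on $V$ is finite.} We compute this measure by \eqref{S1} and \eqref{S2}. Discs in leaves contribute nothing, by (1). The measure does not charge the pluripolar set $\{W=0\}$. So only the set $\MM^+$ of good discs contributes.

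For $f\in\MM^+$ put $v_f=\log(f^*e^\lambda/\omega_{\DD})$. Then $v_f\leqslant C$ and $\omega_{\DD}+dd^cv_f=f^*T$ wherever $v_f$ is locally bounded. Since $\mu$ is finite and invariant, the function $\zeta\mapsto\int_{\MM^+}\max(v_f(\zeta),-j)\,d\mu$ is a finite constant. Thus
$$\int_{\MM^+}\int_{\DD}\chi\,\big(\omega_{\DD}+dd^c\max(v_f,-j)\big)\,d\mu=\mu(\MM^+).$$
The inner measure is positive, and equals $f^*T$ on any given compact subset of $f^{-1}(V)$ for large $j$. By Fatou's lemma, $\int_VT\wedge(dd^c\varphi)^r\leqslant\mu(\MM^+)<\infty$.

\emph{Step 4: Comparison.} By \eqref{zeromass} and $T\wedge T=0$ we have $(dd^c(\varphi+\lambda))^n=nT\wedge(dd^c\varphi)^r$ on $V$. By the global form of Josefson's theorem \cite{GZ17}, there is an $\omega$-psh function $\rho_0$ on $X$ equal to $-\infty$ on $X\setminus V$. For $a>0$ consider
$$\max\big(\varphi+\lambda,\ \Psi+\tfrac14\rho_0+a\big).$$
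By \eqref{dom} it equals $\varphi+\lambda$ outside a compact subset of $V$, so the two weights have the same total Monge--Amp\`ere mass. On the plurifine open set where the second entry is strictly larger, its Monge--Amp\`ere measure is at least $(\frac14\omega+\delta\varepsilon\,dd^c\rho)^n$. Letting $a\to\infty$, we find
$$0<\int_V\big(\tfrac14\omega+\delta\varepsilon\,dd^c\rho\big)^n\leqslant n\int_VT\wedge(dd^c\varphi)^r<\infty.$$
This proves (3) and bounds the volume of the graph.
\end{proof}

\begin{proposition}\label{zariski}
If $\FF$ is not algebraically integrable, then $V$ is Zariski open.
\end{proposition}

\begin{proof}
We first show that every $g$ as in Proposition \ref{metric} is rational. Closed polar subsets of a disc are locally complete polar. So by the Skoda--El Mir theorem the current of integration on the graph extends as a closed current across $\Sigma\times\mathbb P^1$, and then across $E\times\mathbb P^1$. By Siu's theorem, the points where its Lelong number is at least $1$ form a proper algebraic subset of $X\times\mathbb P^1$. This subset contains the graph, so $g$ is algebraic. Then $ag$ is locally bounded on $X\setminus E$ for some nonzero regular function $a$, and it extends holomorphically across $\Sigma$. Thus $g$ is rational.

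Let $x_0\in\Sigma\setminus E$. Using the \'etale coordinates $(z,t)$ of $X^\circ$, with $z(x_0)=0$, consider the smooth curve $Z=\{z=0\}\subset X\setminus E$. Let $g_0$ be a rational function on $Z$ whose only pole is a simple pole at $x_0$. Embed $X\setminus E$ in an affine space and let $\phi=C\log(1+\|x\|^2)$, with $C$ so large that $\int_Z|g_0|e^{-\phi}|dt|^2<\infty$. Put $d\sigma=e^{-\phi}(1+|z|^2)^{-2r}|dz\wedge dt|^2$.

We extend $g_0$ with an $L^1$ bound, by the iteration of Berndtsson and P\u{a}un \cite{BP10}. Let $g_1$ be any holomorphic extension of $g_0|_{Z\cap V}$ to the Stein manifold $V$. The Ohsawa--Takegoshi theorem with weight $\phi+\log|g_j|$ gives an extension $g_{j+1}$ with $\int_V|g_{j+1}|^2|g_j|^{-1}d\sigma\leqslant C_0$, where $C_0$ does not depend on $j$. For compact $K\subset V$, the numbers $a_j=\int_K|g_j|\,d\sigma$ satisfy $a_{j+1}^2\leqslant C_0a_j$, so $\limsup a_j\leqslant C_0$. A subsequence therefore converges to an extension $g$ with $\int_V|g|\,d\sigma\leqslant C_0$. By H\"older's inequality $|g|^p$ is integrable on $X$ for small $p$.

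So $g$ is rational, and it is not regular at $x_0$. Its polar divisor has a component through $x_0$. Off $E$ this component lies in $\Sigma$, so it is invariant by Proposition \ref{polar}. Thus $\Sigma\setminus E$ is a union of invariant algebraic hypersurfaces of $X\setminus E$. By Jouanolou's theorem \cite{Jou78} there are finitely many.
\end{proof}

\begin{proposition}\label{pullback}
If $\FF$ is not algebraically integrable, then the hypotheses of Theorem \ref{touzet} hold on a smooth birational model of $X$.
\end{proposition}

\begin{proof}
Let $X'\to X$ be a generically finite surjective morphism from a projective manifold, with induced foliation $\FF'$. Let $H$ be a simple normal crossing divisor such that $X'\setminus H$ is \'etale over $V$, and let $D$ be the sum of its invariant components. Pull back the weight $\lambda$ of Proposition \ref{metric}, for $g=0$. By (1) it extends across the general point of a non-invariant component of $H$. By (2) we have $e^\lambda\leqslant C|w|^{-2}$ near the general point of an invariant component $\{w=0\}$. So $\lambda$ extends to a psh weight on $N^*_{\FF'}+D$.

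It remains to show that $\kappa(N^*_{\FF'}+D)=-\infty$ when $X'\to X$ is birational. Suppose not, and extract a root of a section. Replacing $X'$ by a resolution of the resulting cover, we may assume that $\FF'$ is defined by a logarithmic 1-form $\theta$, whose zeros and poles lie in $H$. Such a form is closed, so the components of its divisor are invariant. The effective divisor $D_0=\operatorname{div}\theta+D$ represents $N^*_{\FF'}+D$. The form $\theta$ has no pole along a component of $D_0$ and restricts to zero on it. Taking residues, we see that $D_0$ does not meet the poles of $\theta$.

Restrict to a sufficiently general complete intersection surface. By (3), the class of $D_0$ on this surface contains a positive current other than $[D_0]$. So the positive part $D_1\leqslant D_0$ of its Zariski decomposition is a nonzero nef effective divisor. Near the support of $D_1$ we have $\theta=dh$, with $h$ holomorphic and zero on this support. Since $D_1$ is nef and $D_1\cdot\operatorname{div}h=0$, no other component of $\operatorname{div}h$ meets $D_1$. Hence the nearby fibres of $h$ are compact, and the restricted foliation is algebraically integrable. Then so is $\FF'$ (see \cite[Lemma 4]{PS20}), a contradiction.
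\end{proof}

\section{The classification}\label{class}

\begin{proof}[Proof of Theorem (A)]
Let $K_{\FF}$ be not big. If $\FF$ is algebraically integrable, let $\pi\colon X\dashrightarrow M$ be a rational first integral onto a curve, and go to Step 3. Otherwise Proposition \ref{pullback} and Theorem \ref{touzet} give a rational map $\pi\colon X\dashrightarrow M=\DD^N/\Gamma$ with $N\geqslant2$. On a Zariski open set it has a multivalued lift $(\pi_1,\dots,\pi_N)$, and $\FF$ is given by $d\pi_1=0$.

\emph{Step 1: We may assume that $d\pi_j|_{\FF}\neq0$ for $j\geqslant2$.} Let $Z$ be the Zariski closure of $\pi(X)$. The smallest weakly special subvariety containing $Z$ is uniformized by a totally geodesic polydisc in $\DD^N$. Its stabilizer in $\Gamma$ contains the monodromy of the lift. The stabilizer acts on this polydisc as a lattice whose projections to the factors are injective, hence as an irreducible lattice. Replacing $M$ by the quotient, we may assume that $Z$ lies in no proper weakly special subvariety. We still have $N\geqslant2$, as $\FF$ is not algebraically integrable.

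We use the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT19}. It implies that if the preimage of $Z$ meets an algebraic subvariety of $\DD^N$ of codimension $a$ in a component of dimension greater than $\dim Z-a$, then this component maps into a proper weakly special subvariety. Suppose that $d\pi_j|_{\FF}=0$ for some $j\geqslant2$. The image of a very general plaque has dimension $\dim Z-1$, is Zariski dense in $Z$, and lifts to a set on which $z_1$ and $z_j$ are constant. This contradicts the theorem with $a=2$.

\emph{Step 2: The map $\pi$ is dominant.} Let $j\geqslant2$. The tautological foliations are algebraic, so $\FF_j=\FF\cap\ker d\pi_j$ is a foliation of rank $r-1$ on $X$. We have $K_{\FF}=K_{\FF_j}+L_j$, where $L_j=(\FF/\FF_j)^*$. The class $K_{\FF_j}$ is pseudoeffective by \cite{CP19}. On a Zariski open set the bundle $L_j$ has the psh weight
$$\log\big(\big|d\pi_j|_{\FF}\big|^2(1-|\pi_j|^2)^{-2}\big),$$
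with curvature at least $\pi_j^*\omega_{\DD}$.

This weight extends to $X$. Near the general point of an invariant boundary divisor it is bounded above, by the Schwarz lemma on plaques. Near the general point of a non-invariant one, a small loop around the divisor can be taken in a plaque. Its monodromy fixes $\pi_1$, so it is trivial, because $\Gamma$ projects injectively to the first factor. The lift of $\pi$ is then single-valued and bounded, and it extends across the divisor.

So $K_{\FF}$ has a psh weight with curvature at least $\pi_j^*\omega_{\DD}$. Its average with $\frac1k\log B$ cannot be strictly psh on an open set, by \eqref{zeromass}. Hence $d\pi_j|_{\GG}=0$ for all $j\geqslant2$. The local leaves of $\GG$ therefore map onto open subsets of discs $\DD\times\{z'\}$. These discs are dense in $M$, so $\pi$ is dominant.

\emph{Step 3: Isotriviality.} In both cases $\pi$ is now dominant, the holonomy of $\GG$ sends fibres of $\pi$ to fibres, and a general local leaf of $\GG$ has Zariski dense image. Let $X\dashrightarrow M'\to M$ be the Stein factorization, and let $Y_x$ be the fibre over $M'$ through a general point $x\in U^+$. It is of general type or a point.

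Let $y$ be a nearby point on the leaf of $\GG$ through $x$. Since $\FF$ is pulled back from $M'$, a Zariski open subset of $Y_x$ lifts to $\wt L_x$. By Proposition \ref{bracket}, $\Xi(\cdot,y)$ gives a meromorphic map of maximal rank from this subset to $Y_y$. An equidimensional meromorphic map of maximal rank to a projective variety of general type extends across analytic subsets \cite{KO75}. So this map is rational. The same holds for its local inverse $\Xi(\cdot,x)$, so it is birational.

Let $Y$ be the canonical model of $Y_x$. Over a Zariski open subset of $M'$ the canonical models of the fibres form a family \cite{BCHM10}. The scheme of isomorphisms with $Y$ is of finite type and quasi-finite over $M'$. We have just seen that its image is Zariski dense. So it is generically a torsor under the finite group $\Aut(Y)$. A component gives a finite Galois cover $M''\to M'$, with $M''$ normal and with group $G\subset\Aut(Y)$, such that $X$ is birational to $(M''\times Y)/G$ over $M'$. On $M''\times Y$ the holonomy of $\GG$ acts on $Y$ by a continuous family of automorphisms, hence trivially. So the $Y$-coordinate is constant along $\GG$. Replace $Y$ by an equivariant resolution.

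In the algebraically integrable case $M''$ is a curve, of genus at least 2 because $X$ is of general type. We take for $\Gamma$ the group of all lifts of elements of $G$ to $\DD$, and this case is complete.

\emph{Step 4: There is no ramification.} Let $N\geqslant2$, and let $\widehat M$ be the normalization of a component of $M''\times_M\DD^N$ dominating $\DD^N$. Suppose that $\widehat M\to\DD^N$ is not an isomorphism. By purity it ramifies along a divisor. The branch divisor lies over a proper subvariety of $M$. So it contains no open piece of $\DD\times\{z'\}$ or of $\{z_1\}\times\DD^{N-1}$, since these are dense in $M$. Near a general ramification point there are therefore coordinates $(t,z')$ on $\widehat M$ with
$$z_1=\beta(z')+t^d,\qquad d\geqslant2,$$
where $\beta$ is a submersion.

Let $O$ be the product of a small polydisc in $(t,z')$ and a ball in $Y$, with coordinate $\upsilon$. Let $q\colon O\dashrightarrow X$ be the natural map. By Proposition \ref{zariski}, the complement $O^*$ of a hypersurface containing $\{t=0\}$ is mapped by $q$ locally biholomorphically into $V$. Lift this map to the universal covers, $\wt{O}^*\to\wt U$. By Steps 2 and 3, near the diagonal of $\wt O^*\times\wt O^*$ we have
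$$\Xi(x,y)=q\big(\Delta^{1/d},z'(x),\upsilon(x)\big),\qquad\Delta=t(y)^d+\beta(z'(y))-\beta(z'(x)).$$
The smooth hypersurface $\{\Delta=0\}\subset O\times O$ projects submersively to both factors. Hence $\Delta$ has simple zeros in $O^*\times O^*$, and all its $d$-th roots on $\wt O^*\times\wt O^*$ are analytic continuations of one another. But $\Xi$ is single-valued there. It follows that $q(\eta t,z',\upsilon)=q(t,z',\upsilon)$ whenever $\eta^d=1$.

A general point of $Y$ has trivial stabilizer in $G$. So $(\eta t,z')$ and $(t,z')$ have the same image in $M''$, as well as in $\DD^N$. This is impossible, since $\widehat M\to M''\times\DD^N$ is generically injective.

Thus $\DD^N\to M$ factors through $M''$. So $M''=\DD^N/\Gamma''$ and $M'=\DD^N/\Gamma'$ for finite index subgroups $\Gamma''\lhd\Gamma'\subset\Gamma$ with $\Gamma'/\Gamma''=G$. Then $\FF$ is birational to $\FF_{\Gamma',Y}$.

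\emph{Step 5: The converse.} Let $\FF$ have canonical singularities and be birational to $\FF_{\Gamma,Y}$. Passing to a higher model does not change $h^0(mK_{\FF})$, so we may assume that the map $(\DD^N\times Y)/\Gamma\dashrightarrow X$ contracts no divisor. By the Hurwitz formula for foliations (see \cite[Section 2]{Gol21}), a section of $mK_{\FF}$ pulls back to a holomorphic section on $\DD^N\times Y$. Expand it in a basis of $H^0(Y,mK_Y)$. The coefficients are modular forms of weight $(0,2m,\dots,2m)$ for the kernel of $\Gamma\to\Aut(Y)$. For $N=1$ they are constants. For $N\geqslant2$ and $m>0$ they vanish \cite[Chapter I, \S4]{Fre90}. So $\kappa(K_{\FF})\leqslant n-1$ in the first case, and $\kappa(K_{\FF})=-\infty$ in the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The value of $\nu(K_{\FF})$ follows from Theorem (B). Let $\FF$ be algebraically integrable. The normalization of $X$ in the function field of $M''\times Y$ is ramified in codimension 1 only along invariant divisors. So the $G$-invariant pluricanonical forms of $Y$ descend to sections of multiples of $K_{\FF}$, and $\kappa(K_{\FF})=n-1$. The remaining assertions follow from Proposition \ref{pullback}, by pushing forward to $X$, and from Step 5.
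\end{proof}

Isotriviality fails in higher codimension. Let $S_1\to C$ and $S_2\to C$ be Kodaira fibrations. The threefold $S_1\times_CS_2$ is of general type, and its projection to $S_2$ is not isotrivial. Yet the relative canonical class is pulled back from $S_1$, so it is not big. This suggests the following question.

\begin{question}
Let $\FF$ be a foliation of any rank on a manifold of general type, with $K_{\FF}$ not big. Is $\FF$ always tangent to the fibres of a rational map, possibly constant, whose general fibre is birational to a quotient of a nontrivial product, with $\FF$ tangent to one factor?
\end{question}

\end{document}
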